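\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\BZ{\mathbb Z}
\def\BR{\mathbb R}
\def\la{\langle}
\def\ra{\rangle}
\def\sR{\mathsf R}
\def\sL{\mathsf L}
\def\bA{\mathbf A}
\def\bB{\mathbf B}
\def\bM{\mathbf M}
\def\SL{\mathrm{SL}_2(\mathbb R)}
\def\tSL{\widetilde{\mathrm{SL}_2(\mathbb R)}}
\def\id{\mathrm{id}}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\allowdisplaybreaks
\baselineskip16pt
\title[Smoothly orderable surgeries]{Smoothly orderable surgeries of the figure eight knot and of punctured torus bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We call a slope smoothly orderable if the fundamental group of the corresponding Dehn filling acts non-trivially on the line by increasing $C^2$ diffeomorphisms. Consider a once-punctured torus bundle whose monodromy is a word with $m \ge 1$ letters $\sR$ and $n \ge 1$ letters $\sL$. We show that a slope $r$ with $|r| \ge 1$ is smoothly orderable if and only if $-4/n<r<4/m$, and that all these slopes are detected by representations into the universal cover of $\SL$. In particular, the smoothly orderable slopes of the figure eight knot are exactly those in the interval $(-4,4)$ of Boyer, Gordon and Watson. It follows that there are closed hyperbolic 3-manifolds of arbitrarily large volume whose groups are left orderable but have no non-trivial $C^2$ action on the line.
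\end{abstract}

\maketitle

\section{Introduction}

The L-space conjecture of Boyer, Gordon and Watson \cite{BGW} predicts that the group of an irreducible rational homology 3-sphere is left orderable exactly when the manifold is not an L-space. For such a manifold, left orderability amounts to the existence of a non-trivial action of the group on $\BR$ by increasing homeomorphisms \cite{BRW}. A standard source of actions is $\tSL$, the universal covering group of $\SL$, which acts faithfully and analytically on $\BR$.

Representations into $\tSL$ were used in \cite{BGW} to order the $r$-surgery on the figure eight knot for $r \in (-4,4)$. Hakamata and Teragaito \cite{HT}, Tran \cite{Tr}, Gao \cite{Ga2}, and Khoi, Teragaito and Tran \cite{KTT} obtained intervals of slopes for other double twist knots in this way, and Culler and Dunfield \cite{CD} developed the method for general knots. For hyperbolic double twist knots the conjecture predicts that every rational slope is left orderable, but these intervals always stop short of that. The remaining slopes of the figure eight knot were settled by topological constructions: the integers by Fenley \cite{Fe} (see also \cite{CLW} for $r=\pm 4$), and all rational numbers by Zung \cite{Zu}. It is natural to ask whether the intervals stop only because $\tSL$ is too small, so that a more flexible group of diffeomorphisms would reach the other slopes.

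In this paper we show that the obstruction can be smoothness itself. We call a rational number $r$ a \emph{smoothly orderable slope} if the group of the $r$-filling has a non-trivial homomorphism to the group $\mathrm{Diff}^2_+(\BR)$ of increasing $C^2$ diffeomorphisms of $\BR$.

We work with all once-punctured torus bundles whose monodromy has trace greater than $2$. Such a bundle $X$ is described by a word $w=w_0 \cdots w_{N-1}$ with $m \ge 1$ letters $\sR$ and $n \ge 1$ letters $\sL$, where $N=m+n$. Extend $w$ periodically. Starting from a basis $(A_0,B_0)$ of the group of the fiber, define bases $(A_j,B_j)$ for $j \in \BZ$ by
\begin{equation} \label{rec}
(A_{j+1},B_{j+1}) = \begin{cases} (A_j,\ A_jB_j) & \text{if } w_j=\sR, \\ (B_jA_j,\ B_j) & \text{if } w_j=\sL. \end{cases}
\end{equation}
The group of $X$ is
$$G(w)=\la A_0,B_0,\mu \mid \mu A_0 \mu^{-1}=A_N,\ \mu B_0\mu^{-1}=B_N \ra.$$
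The longitude $\lambda=A_j^{-1}B_j^{-1}A_jB_j$ does not depend on $j$. The pair $(\mu,\lambda)$ is a basis of the peripheral subgroup, and $\mu$ is the degeneracy slope of the monodromy. For $r=p/q$ in lowest terms with $q>0$, let $X_r$ be the Dehn filling of $X$ along $\mu^p\lambda^q$. If $w=\sR\sL$, then $X$ is the exterior of the figure eight knot $C(2,2)$, with meridian $\mu$, and $X_r$ is the usual $r$-surgery.

\begin{thm} \label{main}
Let $X$ be the bundle given by a word with $m \ge 1$ letters $\sR$ and $n \ge 1$ letters $\sL$, and let $r$ be a rational number.
\begin{enumerate}
\item If $r \in (-4/n,4/m)$, then $\pi_1(X_r)$ has a non-trivial homomorphism to $\tSL$.
\item If $r \notin (-4/n,4/m)$ and $|r| \ge 1$, then every homomorphism from $\pi_1(X_r)$ to $\mathrm{Diff}^2_+(\BR)$ is trivial.
\end{enumerate}
\end{thm}

Thus, for $|r| \ge 1$, representations into $\tSL$ detect every slope that any $C^2$ action can detect. If $m,n \le 4$, the theorem determines all smoothly orderable slopes. For the figure eight knot we can also treat actions on the circle.

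\begin{thm} \label{eight}
A rational number $r$ is a smoothly orderable slope of the figure eight knot if and only if $|r|<4$. Moreover, if $r$ is an integer with $|r| \ge 4$, then every action of the group of the $r$-surgery on the circle by orientation preserving $C^2$ diffeomorphisms has finite image.
\end{thm}

By \cite{Zu}, the group $\pi_1(X_r)$ is left orderable for every $X$ as above and every rational $r$. By Theorem \ref{main}, it has no non-trivial $C^2$ action on the line once $|r| \ge 4$, whatever the monodromy. So the L-space conjecture becomes false if the action is required to be $C^2$. In particular, it cannot be proved by constructing smooth actions, even for surgeries on double twist knots. Taking $w=(\sR\sL)^k$ and applying the hyperbolic Dehn surgery theorem gives such examples among closed hyperbolic 3-manifolds of arbitrarily large volume.

The class $C^2$ cannot be replaced by $C^{1+\epsilon}$ for any $\epsilon<1$. Indeed, for an integer $r \ne 0$ the manifold $X_r$ carries a transitive $\BR$-covered Anosov flow with orientable weak foliations \cite{Fe}. The flow may be taken to preserve a smooth volume \cite{As}, and then the action on the leaf space is of class $C^{1+\epsilon}$ \cite{HK}.

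We remark on related work. Gao \cite{Ga1} found left orderable homology spheres with no non-trivial representation into $\mathrm{PSL}_2(\BR)$. Brittenham, Naimi and Roberts \cite{BNR} found graph manifolds with taut foliations of class $C^0$ but none of class $C^2$, and Ghys \cite{Gh} proved rigidity theorems for Anosov flows with smooth weak foliations. We know of no earlier closed hyperbolic 3-manifold whose group was shown to be left orderable but to have no non-trivial $C^2$ action on the line. Theorem \ref{main} does not decide the slopes in $(-1,1) \setminus (-4/n,4/m)$, and our argument does not apply to non-fibered double twist knots.

The proof has three ingredients. The first is a maximum principle, in the spirit of the proof in \cite{BGW} that double branched covers of alternating links are not left orderable. It shows that $\mu$ and $\lambda$ have a common fixed point when $|r| \ge 1$. At that point the fiber group defines a circle map with a break, and conjugation by $\mu$ renormalizes this map. The second ingredient is the principle, due to Khanin and Vul \cite{KV}, that renormalizations of such maps converge to pairs of M\"obius transformations. Our pair is fixed by renormalization, so it is itself M\"obius. We prove the $C^2$ version that we need. The third ingredient is the exact range of slopes of these pairs. Periodic M\"obius pairs were studied by Khanin and Khmelev \cite{KK}, and real representations of punctured torus bundles were constructed from ideal triangulations by Danciger \cite{Da}. We give a direct construction from which the slopes can be read off.

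The paper is arranged as follows. Section \ref{sec:fix} finds the fixed point, Section \ref{sec:real} studies the real representations, and Section \ref{sec:ren} carries out the renormalization. Theorems \ref{main} and \ref{eight} are proved in Section \ref{sec:proof}.

\section{Peripheral fixed points} \label{sec:fix}

All actions on $\BR$ are by increasing homeomorphisms, and products act from right to left. We write $f<g$ if $f(z)<g(z)$ for all $z$, and similarly $f \le g$. For every $j \in \BZ$ we have $\mu A_j\mu^{-1}=A_{j+N}$, $\mu B_j\mu^{-1}=B_{j+N}$ and
\begin{equation} \label{conj}
A_jB_j=B_jA_j\lambda, \qquad B_j^{-1}A_jB_j=A_j\lambda, \qquad A_j^{-1}B_jA_j=B_j\lambda^{-1}.
\end{equation}

\begin{lemma} \label{sym}
The presentation of $G(w)$ has the following two symmetries.
\begin{enumerate}
\item[(a)] The pairs $(B_j,A_j)$ satisfy \eqref{rec} for the word obtained by interchanging $\sR$ and $\sL$. The corresponding peripheral basis is $(\mu,\lambda^{-1})$.
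\item[(b)] The pairs $(A_{-j}\lambda, B_{-j}^{-1})$ satisfy \eqref{rec} for the reversed word, whose $j$-th letter is $w_{-j-1}$. The corresponding peripheral basis is $(\mu^{-1},\lambda^{-1})$.
\end{enumerate}
Thus {\rm (a)} replaces $(m,n,r)$ by $(n,m,-r)$, while {\rm (b)} preserves $(m,n,r)$.
\end{lemma}

\begin{proof}
Part (a) is immediate. For (b), if $w_i=\sR$ then $A_i=A_{i+1}$ and $B_i^{-1}=B_{i+1}^{-1}A_{i+1}=(A_{i+1}\lambda)B_{i+1}^{-1}$. If $w_i=\sL$ then $B_i=B_{i+1}$ and $A_i\lambda=B_{i+1}^{-1}(A_{i+1}\lambda)$. Conjugation by $\mu^{-1}$ shifts the new pairs by $N$. Finally $(A_i\lambda)^{-1}B_i(A_i\lambda)B_i^{-1}=\lambda^{-1}$ by \eqref{conj}.
\end{proof}

\begin{lemma} \label{max}
Suppose $G(w)$ acts on $\BR$ with $\mu>\id$. If $w_j=\sR$, then $\mu^{-1}<A_j\lambda$ and $A_j<\mu$.
\end{lemma}

\begin{proof}
Fix $z \in \BR$ and put $a_i=A_i^{-1}(z)$, $b_i=B_i^{-1}(z)$. If $w_i=\sR$, then $a_{i+1}=a_i$ and $b_{i+1}=B_i^{-1}(a_i)$, so $b_{i+1}-b_i$ has the sign of $a_i-z$. If $w_i=\sL$, then $b_{i+1}=b_i$ and $a_{i+1}=A_i^{-1}(b_i)$, so $a_{i+1}-a_i$ has the sign of $b_i-z$. Induction gives two consequences.
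\begin{enumerate}
\item[(i)] If $a_k \ge z$ and $b_k \ge z$, then the same holds for all indices $i \ge k$, and $b_i$ is non-decreasing in $i$ for $i \ge k$.
\item[(ii)] If $a_k \ge z \ge b_k$, then the same holds for all indices $i \le k$, and $b_i$ is non-decreasing in $i$ for $i \le k$.
\end{enumerate}
Since $\mu>\id$, we also have $b_{i+N}=\mu B_i^{-1}\mu^{-1}(z)<\mu(b_i)$ for all $i$.

Suppose $b_{j+1} \ge \mu(b_j)$. Then $b_{j+1}>b_j$, so $a_{j+1}=a_j>z$. If $b_{j+1} \ge z$, then (i) gives $b_{j+1} \le b_{j+N}<\mu(b_j)$. If $b_{j+1}<z$, then (ii) gives $b_{j+1}<\mu(b_{j+1-N}) \le \mu(b_j)$. Both are contradictions, so $b_{j+1}<\mu(b_j)$. Now $b_{j+1}=(A_j\lambda)^{-1}(b_j)$, and $b_j$ ranges over $\BR$ as $z$ does. Hence $(A_j\lambda)^{-1}<\mu$, which is the first inequality.

For the second, apply the first to the pairs of Lemma \ref{sym}(b), with the order of $\BR$ reversed. The roles of $\mu$ and $A_j\lambda$ are then played by $\mu^{-1}$ and $(A_{j+1}\lambda)\lambda^{-1}=A_j$.
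\end{proof}

\begin{proposition} \label{fixed}
If $|r| \ge 1$, then $\mu$ and $\lambda$ have a common fixed point in every action of $\pi_1(X_r)$ on $\BR$.
\end{proposition}

\begin{proof}
By Lemma \ref{sym}(a) we may assume $r=p/q$ with $p \ge q>0$. Suppose $\mu$ has no fixed point. Reversing $\BR$ if necessary, we have $\mu>\id$. Then $(\mu\lambda)^q=\mu^{q-p} \le \id$, so $\mu\lambda \le \id$. Choose $j$ with $w_j=\sR$. By Lemma \ref{max} we have $A_j>\mu^{-1}\lambda^{-1} \ge \id$, so the conjugate $B_j^{-1}A_jB_j=A_j\lambda$ satisfies $A_j\lambda>\id$. But the same lemma gives $A_j\lambda<\mu\lambda \le \id$, a contradiction.

Hence $\mu$ has a fixed point. This point is fixed by $\lambda^q=\mu^{-p}$, and therefore by $\lambda$.
\end{proof}

\section{Real representations} \label{sec:real}

For a representation $\rho: G(w) \to \SL$, write $\bA_j=\rho(A_j)$, $\bB_j=\rho(B_j)$ and $\bM=\rho(\mu)$. We call $\rho$ \emph{admissible} if $\bM=\diag(\tau^{1/2},\tau^{-1/2})$ with $0<\tau<1$, and for all $j \ge 0$
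\begin{itemize}
\item the $(2,2)$ entries of $\bA_j$, $\bB_j$, $\bA_j\bB_j$ and $\bB_j\bA_j$ are positive;
\item the $(1,2)$ entry of $\bA_j$ is positive, and that of $\bB_j$ is negative.
\end{itemize}
Conjugation by $\bM$ multiplies $(1,2)$ entries by $\tau$ and $(2,1)$ entries by $\tau^{-1}$, so these conditions then hold for all $j \in \BZ$. Since $\lambda$ commutes with $\mu$, we have $\rho(\lambda)=\diag(\ell,\ell^{-1})$, and $\ell>0$ because $\bA_j\bB_j=\bB_j\bA_j\rho(\lambda)$. The \emph{slope} of $\rho$ is
$$r(\rho)=\frac{2\log \ell}{\log(1/\tau)}.$$
Note that $\rho(\mu^p\lambda^q)=I$ if and only if $p/q=r(\rho)$.

Suppose $r(\rho)>0$, that is, $\ell>1$. Taking traces in the last two identities of \eqref{conj}, we find that each pair $(\bA,\bB)=(\bA_j,\bB_j)$ has the form
\begin{equation} \label{form}
\bA=\left[ \begin{array}{cc} x & u \\ u' & \ell x \end{array} \right], \qquad
\bB=\left[ \begin{array}{cc} \ell y & v \\ v' & y \end{array} \right], \qquad
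\ell x^2-uu'=\ell y^2-vv'=1,
\end{equation}
where $x,y>0$ and $u>0>v$. For matrices of this form, the relation $\bA\bB=\bB\bA\diag(\ell,\ell^{-1})$ is equivalent to
\begin{equation} \label{comm}
uv'-\ell vu'=\ell(\ell-1)xy.
\end{equation}
When it holds, we put $d=u'v+\ell xy$, $e=xv+yu$ and $e'=xv'+yu'$, and obtain
\begin{equation} \label{prod}
\bA\bB=\left[ \begin{array}{cc} \ell d & e \\ \ell e' & d \end{array} \right], \qquad
\bB\bA=\left[ \begin{array}{cc} d & \ell e \\ e' & \ell d \end{array} \right].
\end{equation}
An $\sR$-step replaces $\bB$ by the first of these matrices, and an $\sL$-step replaces $\bA$ by the second.

\begin{lemma} \label{bound}
Every admissible representation has slope less than $4/m$.
\end{lemma}

\begin{proof}
We may assume $\ell>1$. We first show that $u'_j,v'_j>0$ for all $j$. From \eqref{form} and \eqref{comm} we get $\ell ye'-v'd=u'$. So an $\sR$-step changes the ratio $\eta=v'/(\ell y)$ by
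$$\frac{e'}{d}-\frac{v'}{\ell y}=\frac{u'}{\ell yd},$$
where $d>0$ by admissibility. An $\sL$-step does not change $\eta$. If $u'_jv'_j<0$ for all $j$, then $|\eta|$ decreases at each $\sR$-step. This is impossible, since $\eta_N=\eta_0/\tau$.

Hence $u'_jv'_j \ge 0$ for some $j$. As $u>0>v$ and $\ell>1$, equation \eqref{comm} shows that $u'_j,v'_j$ are non-negative and not both zero. Then $e'_j>0$, and by \eqref{prod} both entries are positive after $N$ more steps. By periodicity they are always positive.

It follows that $\ell x^2=1+uu'>1$. An $\sR$-step replaces $v'$ by $\ell e'>\ell xv'>\ell^{1/2}v'$, and an $\sL$-step leaves $v'$ unchanged. Therefore $1/\tau=v'_N/v'_0>\ell^{m/2}$, which says that $r(\rho)<4/m$.
\end{proof}

\begin{lemma} \label{exist}
Every real number $r \in (0,4/m)$ is the slope of an admissible representation.
\end{lemma}

\begin{proof}
Shifting indices, we may assume $w_0=\sR$. Fix $\ell>1$ for the moment. Call a pair \eqref{form} \emph{positive} if it satisfies \eqref{comm} and $x,y,u,u',v'>0>v$. To such a pair we attach the positive parameters
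$$\alpha=-\frac{xv}{yu}, \qquad \beta=\frac{xv'}{yu'}.$$
In these terms, \eqref{comm} and the two determinant conditions read
\begin{equation} \label{param}
uu'=\frac{\ell(\ell-1)x^2}{\beta+\ell\alpha}, \qquad
\ell x^2=\frac{\beta+\ell\alpha}{\beta+\ell\alpha-\ell+1}, \qquad
\ell y^2=\frac{\beta+\ell\alpha}{\beta+\ell\alpha+(\ell-1)\alpha\beta}.
\end{equation}
So the parameters determine a positive pair up to conjugation by a positive diagonal matrix, and all values $\alpha>1$, $\beta>0$ occur.

Put $k=(\beta+\ell\alpha)/(\beta+\alpha)$. Then
$$d=\ell xy/k, \qquad e=yu(1-\alpha), \qquad e'=yu'(1+\beta).$$
By \eqref{prod}, an $\sR$-step preserves positivity if $\alpha>1$, and an $\sL$-step preserves it if $\alpha<1$. The parameters before and after the $j$-th step are related by
\begin{equation} \label{steps}
\begin{array}{lll}
\alpha_j=1+\dfrac{\ell}{k_j}\,\alpha_{j+1}, & \qquad \beta_{j+1}=k_j(1+\beta_j) & \quad \text{if } w_j=\sR, \\[12pt]
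\dfrac{1}{\alpha_j}=1+\dfrac{1}{k_j\alpha_{j+1}}, & \qquad \dfrac{1}{\beta_{j+1}}=\dfrac{k_j}{\ell}\Big(1+\dfrac{1}{\beta_j}\Big) & \quad \text{if } w_j=\sL.
\end{array}
\end{equation}
Moreover, an $\sR$-step multiplies $v'$ by $\ell x(1+1/\beta)$.

We now treat the $k_j$ as free variables. Given $\ell \ge 1$ and $s=(s_0,\dots,s_{N-1}) \in [0,1]^N$, put $k_j=1+(\ell-1)s_j \in [1,\ell]$ and extend periodically. Since both letters occur in $w$, the recursion \eqref{steps} over one period is a M\"obius transformation with positive coefficients. Here we read it backwards for $\alpha$ and forwards for $\beta$. Hence there are unique positive $N$-periodic solutions $(\alpha_j)$ and $(\beta_j)$, and they depend continuously on $(\ell,s)$.

If $w_j=\sR$, then $\alpha_j>1$ and $\beta_{j+1}>1$. If $w_j=\sL$, then $\alpha_j<1$, $1/\alpha_j \le 1+1/\alpha_{j+1}$ and $1/\beta_{j+1} \le 1+1/\beta_j$. Therefore $\alpha_j,\beta_j>1/(n+1)$ for all $j$. For $w_j=\sR$, let
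$$g_j=\frac{\beta_j+\ell\alpha_j}{\beta_j+\ell\alpha_j-\ell+1}=1+\frac{\ell-1}{1+\beta_j+\ell(\alpha_j-1)}.$$
Since $\alpha_j-1 \ge \alpha_{j+1}>1/(n+1)$, we have $1 \le g_j \le n+2$. So the continuous function
$$\Lambda(\ell,s)=\prod_{0 \le j<N,\ w_j=\sR}\sqrt{\ell g_j}\,\Big(1+\frac{1}{\beta_j}\Big)$$
satisfies $1<\Lambda \le C\ell^{m/2}$, where $C=(n+2)^{3m/2}$.

Because $mr/4<1$, there is $\ell_*>1$ with $(C\ell_*^{m/2})^{r/2} \le \ell_*$. The map
$$(\ell,s) \longmapsto \Big(\Lambda(\ell,s)^{r/2},\ \Big(\frac{\alpha_j}{\alpha_j+\beta_j}\Big)_{0 \le j<N}\Big)$$
sends $[1,\ell_*] \times [0,1]^N$ to itself, so it has a fixed point by Brouwer's theorem. At this point
$$\ell=\Lambda^{r/2}>1 \qquad \text{and} \qquad k_j=\frac{\beta_j+\ell\alpha_j}{\beta_j+\alpha_j} \quad \text{for all } j.$$

Let $(\bA_0,\bB_0)$ be a positive pair with parameters $(\alpha_0,\beta_0)$, and define $(\bA_j,\bB_j)$ by \eqref{rec}. By induction, this is a positive pair with parameters $(\alpha_j,\beta_j)$ for every $j \ge 0$. Since the parameters are periodic, $(\bA_N,\bB_N)$ is the conjugate of $(\bA_0,\bB_0)$ by some $\bM=\diag(\tau^{1/2},\tau^{-1/2})$. By \eqref{param} we have $\ell x_j=\sqrt{\ell g_j}$ at each $\sR$-step, so $1/\tau=v'_N/v'_0=\Lambda>1$. We have obtained an admissible representation of slope $2\log\ell/\log\Lambda=r$.
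\end{proof}

\begin{lemma} \label{lift}
An admissible representation $\rho$ of rational slope $r$ lifts to a non-trivial homomorphism $\pi_1(X_r) \to \tSL$.
\end{lemma}

\begin{proof}
Let $\tSL$ act on the line of angles of non-zero vectors in $\BR^2$, measured from the vector $(0,1)$. This action commutes with translation by $\pi$. Let $U \subset \SL$ be the set of matrices with positive $(2,2)$ entry. Each $P \in U$ has a unique lift $\tilde P$ with $|\tilde P(0)|<\pi/2$.

Suppose $P$, $Q$ and $PQ$ lie in $U$. Then $|\tilde P\tilde Q(0)-\tilde P(0)|<\pi$, so $|\tilde P\tilde Q(0)|<3\pi/2$. This angle has positive cosine, so it lies in $(-\pi/2,\pi/2)$. Hence $\tilde P\tilde Q=\widetilde{PQ}$.

It follows that the lifts of $\bA_j$, $\bB_j$, $\bM$ and $\rho(\lambda)$ satisfy \eqref{rec} and the relations $\mu A_0=A_N\mu$, $\mu B_0=B_N\mu$ and $A_0B_0=B_0A_0\lambda$. The positive diagonal matrices form a group contained in $U$, so the lifts also satisfy $\mu^p\lambda^q=1$. The homomorphism is non-trivial since $\bM \ne I$.
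\end{proof}

\section{Renormalization of $C^2$ actions} \label{sec:ren}

\begin{proposition} \label{rigid}
Suppose $G(w)$ acts on $\BR$ by $C^2$ diffeomorphisms, and $z$ is a point fixed by $\mu$ and $\lambda$ but not by the whole group. Then, possibly after applying the symmetry of Lemma \ref{sym}{\rm (b)}, there is an admissible representation with $\tau=\mu'(z)$ and $\ell^2=\lambda'(z)$.
\end{proposition}

\begin{proof}
We may assume $z=0$. Put $a_j=A_j(0)$, $b_j=B_j(0)$ and $c_j=A_j(b_j)=B_j(a_j)$. The last equality holds because $\lambda(0)=0$. An $\sR$-step replaces $(a_j,b_j)$ by $(a_j,c_j)$, and an $\sL$-step replaces it by $(c_j,b_j)$. Also $a_{j+N}=\mu(a_j)$ and $b_{j+N}=\mu(b_j)$, so the signs of $a_j$ and $b_j$ are periodic.

\smallskip
\emph{Step 1. Signs.} The numbers $a_j,b_j$ are never both zero, since $A_j,B_j,\mu$ generate $G(w)$. If $a_j,b_j \ge 0$ for some $j$, then $c_j \ge \max\{a_j,b_j\}>0$. Both numbers are then positive after $N$ more steps, and by periodicity they are always positive. Likewise, if $a_j,b_j \le 0$ for some $j$, they are always negative. In these two cases we apply Lemma \ref{sym}(b), noting that $A_j\lambda(0)$ and $B_j^{-1}(0)$ have opposite signs.

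We may therefore assume $a_jb_j<0$ for all $j$. Each step leaves one of the two numbers unchanged, so the signs do not depend on $j$. Reversing $\BR$ if necessary, we have $b_j<0<a_j$ for all $j$. Put
$$I_j=[b_j,0], \qquad J_j=[0,a_j], \qquad K_j=[b_j,a_j].$$
Then $b_j<c_j<a_j$, and $A_j(I_j)=[c_j,a_j]$, $B_j(J_j)=[b_j,c_j]$. The intervals $K_j$ are nested, and $K_{j+N}=\mu(K_j)$.

\smallskip
\emph{Step 2. Bounded distortion.} For $j \ge 0$, the recursion \eqref{rec} expresses $A_j$ and $B_j$ as positive words in $A_0,B_0$. Apply the letters of $A_j$ to $I_j$ one at a time, and do the same for $B_j$ and $J_j$. Let $\mathcal P_j$ be the list of all intervals to which a letter is applied.

We claim that $\mathcal P_j$ is a partition of $K_0$ into intervals with disjoint interiors, that $A_0$ is only applied to subintervals of $I_0$, and that $B_0$ is only applied to subintervals of $J_0$. This is clear for $j=0$. If $w_j=\sR$, then $J_{j+1}=J_j$ and $I_j=B_j(J_j) \cup I_{j+1}$. So $\mathcal P_{j+1}$ is obtained from $\mathcal P_j$ by cutting $I_j$ and each of its successive images in two. If $w_j=\sL$, the same holds with $J_j=J_{j+1} \cup A_j(I_j)$. This proves the claim.

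Let $V$ be the total variation of $\log A_0'$ on $I_0$ plus that of $\log B_0'$ on $J_0$. By the claim and the chain rule, $\log g'$ varies by at most $V$ on $I_j$ whenever $g$ is a suffix of the word $A_j$, including $A_j$ itself. The same holds for $B_j$ and $J_j$.

\smallskip
\emph{Step 3. The meridian is a linear contraction.} Let $\delta>0$ be the minimum of $\mu'$ on $K_0$. For $j \ge 0$ we have $a_{j+1} \ge \mu(a_j) \ge \delta a_j$, and similarly $|b_{j+1}| \ge \delta|b_j|$.

Suppose $w_j=\sR$ and $w_{j+1}=\sL$. Then $A_j$ maps $I_j$ onto $[b_{j+1},a_{j+1}]$, and it maps $[b_j,b_{j+1}]$ onto $[b_{j+1},a_{j+2}]$. By Step 2,
$$1-\frac{b_{j+1}}{b_j} \ge e^{-V}\,\frac{a_{j+2}-b_{j+1}}{a_{j+1}-b_{j+1}} \ge e^{-V}\,\frac{a_{j+2}}{a_{j+1}} \ge \delta e^{-V}.$$
Symmetrically, if $w_j=\sL$ and $w_{j+1}=\sR$, then $1-a_{j+1}/a_j \ge \delta e^{-V}$. Both situations occur in every period. With $\theta=1-\delta e^{-V}<1$ we obtain $a_{j+N} \le \theta a_j$ and $|b_{j+N}| \le \theta|b_j|$. Hence $\mu^k(K_0)$ shrinks exponentially to $0$, and $\tau:=\mu'(0) \le \theta<1$.

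We now use the classical linearization. For $h_k=\tau^{-k}\mu^k$, the sums
$$\log h_k'=\sum_{i<k}\log\frac{\mu' \circ \mu^i}{\tau}, \qquad \frac{h_k''}{h_k'}=\sum_{i<k}\Big(\frac{\mu''}{\mu'} \circ \mu^i\Big)(\mu^i)'$$
converge uniformly on $K_0$. So $h=\lim h_k$ is a $C^2$ coordinate on $K_0$ with $h \circ \mu=\tau h$. From now on we work in $K_0$ with this coordinate, so that $\mu$ is multiplication by $\tau$. Step 2 remains valid with a new constant $V$.

\smallskip
\emph{Step 4. The mesh of $\mathcal P_{kN}$ tends to zero.} The partition $\mathcal P_N$ cuts each of $I_0$ and $J_0$ into at least two pieces. Conjugating by the linear map $\mu^k$, we see that $\mathcal P_{(k+1)N}$ cuts $I_{kN}$ and $J_{kN}$ in the same proportions. Every interval of $\mathcal P_{kN}$ is the image of $I_{kN}$ or $J_{kN}$ under a suffix $g$ as in Step 2, and it is cut into the images of these pieces. By bounded distortion there is $\theta_1<1$, independent of $k$, such that each interval of $\mathcal P_{(k+1)N}$ has at most $\theta_1$ times the length of the interval of $\mathcal P_{kN}$ containing it.

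\smallskip
\emph{Step 5. The maps $A_0|_{I_0}$ and $B_0|_{J_0}$ are M\"obius.} For an increasing $C^2$ diffeomorphism $g$ between compact intervals, put
$$D_g(x,y)=\log\frac{g(x)-g(y)}{x-y}=\log\int_0^1 g'\big(y+s(x-y)\big)\,ds.$$
For four points $x_1,\dots,x_4$, let
$$\Delta_g=D_g(x_1,x_3)-D_g(x_2,x_3)-D_g(x_1,x_4)+D_g(x_2,x_4).$$
This is the logarithm of the factor by which $g$ changes their cross ratio, so it is additive under composition. The function $\partial_xD_g$ is uniformly continuous, and
$$\Delta_g=\int_{x_2}^{x_1}\big(\partial_xD_g(x,x_3)-\partial_xD_g(x,x_4)\big)\,dx.$$
Hence there is a non-decreasing function $\omega$, with $\omega(\epsilon) \to 0$ as $\epsilon \to 0$, which has the following property. If $g$ is $A_0|_{I_0}$ or $B_0|_{J_0}$ and the four points lie in an interval of length $\epsilon$, then $|\Delta_g| \le \epsilon\,\omega(\epsilon)$.

Take four points in $I_0$. Since $A_{kN}=\mu^kA_0\mu^{-k}$ and $\mu$ is linear, $\Delta_{A_0}$ at these points equals $\Delta_{A_{kN}}$ at their images in $I_{kN}$. Summing over the letters of $A_{kN}$ and using Step 2, we get
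$$|\Delta_{A_0}| \le |K_0|\;\omega(\operatorname{mesh}\mathcal P_{kN}).$$
The right side tends to $0$ by Step 4. So $A_0$ preserves cross ratios on $I_0$, and it is M\"obius there. The same argument applies to $B_0$ on $J_0$.

\smallskip
\emph{Step 6. The representation.} Choose $\bA_0,\bB_0 \in \SL$ representing these two maps, with denominators positive on $I_0$ and $J_0$ respectively. Define $\bA_j,\bB_j$ by \eqref{rec}. By Step 2, for $j \ge 0$ these matrices represent $A_j|_{I_j}$ and $B_j|_{J_j}$, again with positive denominators. Similarly, $\bA_j\bB_j$ represents $A_jB_j$ just to the right of $0$, and $\bB_j\bA_j$ represents $B_jA_j$ just to the left of $0$, with positive denominators. Evaluating at $0$ gives all the sign conditions in the definition of admissibility.

Let $\bM=\diag(\tau^{1/2},\tau^{-1/2})$. The matrices $\bM\bA_0\bM^{-1}$ and $\bA_N$ represent the same map on $I_N$, and both have positive $(2,2)$ entry, so they are equal. Likewise $\bM\bB_0\bM^{-1}=\bB_N$. Thus we have an admissible representation.

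Finally, a M\"obius map given by $P \in \SL$ has derivative $P_{22}^{-2}$ at $0$. Since $A_0B_0=B_0A_0\lambda$ and these maps are differentiable at $0$,
$$\lambda'(0)=\frac{(A_0B_0)'(0)}{(B_0A_0)'(0)}=\Big(\frac{(\bB_0\bA_0)_{22}}{(\bA_0\bB_0)_{22}}\Big)^2=\ell^2. \qedhere$$
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{eight}} \label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) For $r=0$, send $A_0,B_0$ to the identity and $\mu$ to any non-trivial element of $\tSL$. For $0<r<4/m$, apply Lemmas \ref{exist} and \ref{lift}. The case $-4/n<r<0$ follows by Lemma \ref{sym}(a).

(2) By Lemma \ref{sym}(a) we may assume $r=p/q \ge \max\{1,4/m\}$. Suppose $\pi_1(X_r)$ acts non-trivially on $\BR$ by $C^2$ diffeomorphisms. The action restricts to each component of the complement of the set of global fixed points. Such a component is diffeomorphic to $\BR$, so we may assume there is no global fixed point.

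By Proposition \ref{fixed}, $\mu$ and $\lambda$ fix a point $z$. Since the symmetry of Lemma \ref{sym}(b) preserves $m$ and $r$, Proposition \ref{rigid} lets us assume that there is an admissible representation $\rho$ with $\tau=\mu'(z)$ and $\ell^2=\lambda'(z)$. Differentiating $\mu^p\lambda^q=\id$ at $z$ gives $\tau^p\ell^{2q}=1$. Hence $r(\rho)=r \ge 4/m$, which contradicts Lemma \ref{bound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eight}]
The first statement is Theorem \ref{main} for $w=\sR\sL$.

Let $r$ be an integer with $k=|r| \ge 4$, and suppose $\pi_1(X_r)$ acts on $\BR/\BZ$ by orientation preserving $C^2$ diffeomorphisms. Lift $A_0,B_0,\mu$ to diffeomorphisms of $\BR$ commuting with $T(x)=x+1$. The two relations of $G(\sR\sL)$ hold up to powers of $T$. Changing the lifts of $A_0$ and $B_0$ changes the two exponents by an arbitrary vector in the image of $I-\Phi$, where $\Phi$ is the monodromy matrix. Since $\det(I-\Phi)=-1$, we may choose the lifts so that both relations hold. The surgery relation then becomes $\mu^r\lambda=T^i$ for some integer $i$.

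Let $\sigma=r/k \in \{1,-1\}$ and $\nu=\mu^kT^{-\sigma i}$. Then
$$\nu A_0\nu^{-1}=A_{2k}, \qquad \nu B_0\nu^{-1}=B_{2k}, \qquad \nu^\sigma\lambda=\id.$$
So $A_0,B_0,\nu$ define a $C^2$ action on $\BR$ of the group of the $\sigma$-filling of the bundle with word $(\sR\sL)^k$. For this word $m=n=k \ge 4$, so $\sigma \notin (-4/n,4/m)$. By Theorem \ref{main}(2), the maps $A_0$, $B_0$ and $\nu$ are all the identity. The image of $\pi_1(X_r)$ in the diffeomorphism group of the circle is therefore generated by $\mu$, and has order dividing $k$.
\end{proof}

\end{document}
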